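\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,enumerate,stmaryrd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Nc}{\mathcal{N}}\newcommand{\Cc}{\mathcal{C}}\newcommand{\Vc}{\mathcal{V}}\newcommand{\Oc}{\mathcal{O}}
\newcommand{\G}{\Gamma}\newcommand{\f}{\varphi}
\newcommand{\nn}{\llbracket 1,n\rrbracket}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\nr}[1]{\Vert #1\Vert}
\newcommand{\hs}[1]{\Vert #1\Vert_{\mathsf{HS}}}
\renewcommand{\Re}{\mathsf{Re}\,}\renewcommand{\Im}{\mathsf{Im}\,}
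\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\newcommand{\stepp}{\noindent $\bullet$\quad}

\begin{document}

\title{Ginibre statistics for damped waves on quantum ring graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the damped wave equation on metric graphs made of $n$ strands, closed into a ring and coupled at reflectionless vertices. The graph, its incommensurate lengths and the damping are deterministic. Assume that the ring is longer than a fixed power of a classical meeting time and that the fluctuations of the damping are weak. We prove that the spectrum, seen from a typical high frequency, is then close to the two-dimensional Coulomb gas on a cylinder. This gas depends only on $n$ and on the variance of the damping along classical trajectories. As a consequence, the eigenfrequencies of wide rings have Ginibre local statistics, as predicted for dissipative chaotic systems, and their imaginary parts are uniformly distributed on an explicit interval. The results apply to explicit graphs of degree four.
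\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum ring graphs}

Fix two integers $n\geq2$ and $T\geq2$. A \emph{ring graph} $\G$ of width $n$ with $T$ layers has $nT$ edges $e=(t,j)$, where $t\in\Z/T\Z$ is the layer and $j\in\nn$ is the strand. The edge $e$ is a copy of $[0,\ell_e]$. Consecutive layers are joined by real orthogonal $n\times n$ matrices $O_t$. For a function $w=(w_{t,j})$ on $\G$ we write $w_t(0)=(w_{t,j}(0))_j$ and $w_t(\ell_t)=(w_{t,j}(\ell_{t,j}))_j$, and we impose
\begin{equation}\label{e:vertex}
w_{t+1}(0)=O_t\,w_t(\ell_t),\qquad w'_{t+1}(0)=O_t\,w'_t(\ell_t).
\end{equation}
The vertices of $\G$ correspond to the blocks of the matrices $O_t$. For instance, a $2\times2$ block is a vertex of degree four. With these conditions, $H=-d^2/dx^2$ is a non-negative selfadjoint operator on $L^2(\G)$. A wave crosses each vertex without changing its sense of rotation, so $\G$ is unidirectional in the sense of Akila and Gutkin \cite{AG}.

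Given a non-negative $a\in L^\infty(\G)$, we consider the damped wave equation
\begin{equation}\label{e:dwe}
\partial_s^2u+Hu+2a\,\partial_su=0 .
\end{equation}
Its \emph{eigenfrequencies} are the $k\in\C$ for which it has a non-zero solution $e^{-iks}w(x)$. They are the zeros of the secular determinant of Section \ref{s:secular}, and we count them with their order. The number $-\Im k$ is the decay rate of the mode.

Rivi\`ere and Royer \cite{RR} found the limit distribution of the eigenvalue shifts of a star graph with a complex Robin condition. They presented this as a first step towards the spectrum of damped waves on graphs, and they stressed the problem of identifying the limit distribution of the decay rates. Quantum chaos leads to a finer question. Closed chaotic systems are expected to have Wigner--Dyson statistics \cite{BGS}, and quantum graphs were proposed as a model for this conjecture \cite{KS}. For dissipative systems, Grobe, Haake and Sommers \cite{GHS} predicted the statistics of the Ginibre ensemble. We answer both questions for long ring graphs, by computing the limit of the full joint law of the eigenfrequencies.

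\subsection{Main results}

We set
\[
\abs\G=\sum_e\ell_e,\qquad \Lambda=\frac{\abs\G}n,\qquad \bar a=\frac1{\abs\G}\int_\G a,\qquad b_e=\int_e(a-\bar a).
\]
Thus $\Lambda$ is the mean length of one turn. To look at the spectrum near a frequency $x>0$, we define for $\f\in C_c(\C,\R)$
\[
\Nc_x(\f)=\frac12\sum_{k}\f\big(\Lambda(k-x+i\bar a)\big),
\]
where the sum runs over the eigenfrequencies. The factor $\frac12$ is there because the two senses of rotation have asymptotically the same spectrum. We begin with a version of the argument of Barra and Gaspard \cite{BG}.

\begin{proposition}\label{p:BG}
Assume that the lengths $\ell_e$ are linearly independent over $\Q$.
\begin{enumerate}[\rm(i)]
\item There is a point process $\Nc_\G$ on $\C$ such that, for $\f\in C_c(\C,\R)$ and $F\in C(\R)$,
\[
\frac1R\int_0^RF\big(\Nc_x(\f)\big)\,dx\xrightarrow[R\to+\infty]{}\E\,F\big(\Nc_\G(\f)\big).
\]
\item The number of eigenfrequencies with $0<\Re k\leq R$ is equivalent to $\abs\G R/\pi$ as $R\to+\infty$. The empirical distribution of the corresponding numbers $\Lambda(\Im k+\bar a)$ converges weakly to a probability measure $\mu_\G$.
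\end{enumerate}
\end{proposition}

The only randomness in $\Nc_\G$ comes from the choice of the frequency. Our purpose is to determine $\Nc_\G$ and $\mu_\G$ in terms of the classical dynamics. This dynamics is the Markov chain $(X_t)$ on $\nn$ with transitions
\[
\Pb(X_{t+1}=i\mid X_t=j)=O_t(i,j)^2 .
\]
We call it the \emph{walker}. It preserves the uniform law, from which it starts unless otherwise stated. Two classical quantities will appear.
\begin{enumerate}[(i)]
\item The \emph{variance of the damping over one turn} is
\[
\sigma^2=\E\Big(\sum_{t=1}^Tb_{t,X_t}\Big)^2 .
\]
\item The \emph{meeting time} $\tau$ is the least integer with the following property. Two independent walkers, started on any two edges of the same layer, occupy the same edge during one of the next $\tau$ steps with probability at least $\frac12$.
\end{enumerate}
For $K\geq1$, we say that $(\G,a)$ satisfies $(\mathrm H_K)$ if the lengths are linearly independent over $\Q$ and
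\begin{equation}\tag{$\mathrm H_K$}
\max_e\ell_e\leq\frac{K\Lambda}T,\qquad \max_e\abs{b_e}\leq\frac K{\sqrt T},\qquad \sigma^2\leq K .
\end{equation}
The first inequality says that no edge is more than $K$ times longer than the average edge. The other two say that the fluctuations of the damping add up to a quantity of order at most one over a turn. The mean damping $\bar a$ is arbitrary.

We now describe the limit. For $v>0$, choose $z_1,\dots,z_n\in\C/2\pi\Z$ on the hypersurface $\sum_j\Im z_j=0$, with density proportional to
\begin{equation}\label{e:gas}
\prod_{j<l}\Big|\sin\frac{z_j-z_l}2\Big|^2\exp\Big(-\frac1{2v}\sum_{j=1}^n(\Im z_j)^2\Big).
\end{equation}
We denote by $\Cc_{n,v}$ the $2\pi$-periodic point process on $\C$ formed by these points. It is the Coulomb gas on a cylinder at inverse temperature $2$ \cite{CFS}, with the height of its centre of mass fixed. For $v=0$ the points are real and form the circular unitary ensemble. Our main result is the following.

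\begin{theorem}\label{t:main}
There is an absolute constant $p\geq10$, and for each $K\geq1$ there is $C>0$, such that the following holds. Assume $(\mathrm H_K)$ and $T\geq C\tau^{100}$, and set
\[
v=\frac{n\,\sigma^2}{n^2-1}.
\]
Then, for every $\f\in C^2(\C,\R)$ supported in $\{\abs z\leq K\}$ and every $1$-Lipschitz $F:\R\to\R$,
\[
\big|\E\,F\big(\Nc_\G(\f)\big)-\E\,F\big(\Cc_{n,v}(\f)\big)\big|\leq C\,\nr\f_{C^2}\,\tau^p\,T^{-1/p}.
\]
\end{theorem}

The couplings, the lengths and the shape of the damping therefore enter the limit only through $\sigma^2$. The estimate is uniform in the width $n$, so it can be used on microscopic scales. We say that a sequence of damped ring graphs is \emph{admissible} if it satisfies $(\mathrm H_K)$ for a fixed $K$, if $T\to+\infty$, and if $T\geq\tau^{p(p+3)}$. Point processes converge in law for the vague topology.

\begin{theorem}[Local statistics]\label{t:local}
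Consider an admissible sequence with $n\to+\infty$.
\begin{enumerate}[\rm(i)]
\item Assume that $n\sigma^2\to+\infty$, and fix $s\in(-1,1)$. Then the image of $\Nc_\G$ by $z\mapsto(z-is\sigma^2)/(2\sqrt v)$ converges to the Ginibre process, that is the determinantal process with kernel
\[
\frac1\pi\exp\Big(\zeta\overline{\zeta'}-\frac{\abs\zeta^2+\abs{\zeta'}^2}2\Big).
\]
\item Assume that $n\sigma^2\to u\in(0,+\infty)$. Then the image of $\Nc_\G$ by $z\mapsto nz$ converges to the determinantal process with kernel
\[
\frac1{(2\pi)^{3/2}\sqrt u}\int_{-1/2}^{1/2}\exp\Big(-ir\,\Re(\zeta-\zeta')-\frac{(\Im\zeta-2ur)^2+(\Im\zeta'-2ur)^2}{4u}\Big)\,dr .
\]
\end{enumerate}
\end{theorem}

The second process is the weakly non-Hermitian process of Fyodorov, Khoruzhenko and Sommers \cite{FKS}, which interpolates between the sine process and the Ginibre process. The transition takes place when $\sigma^2$ is of order $1/n$.

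Next we identify the limit measure. We set $\rho_j=n+1-2j$ for $j\in\nn$.

\begin{theorem}[Decay rates]\label{t:rates}
Consider an admissible sequence.
\begin{enumerate}[\rm(i)]
\item Assume that $n$ is constant and that $v\to v_0$. Then $\mu_\G$ converges weakly to the average over $j\in\nn$ of the Gaussian laws with mean $v_0\rho_j$ and variance $v_0(1-1/n)$.
\item Assume that $n\to+\infty$ and $n\sigma^2\to+\infty$. Then the image of $\mu_\G$ by $y\mapsto y/\sigma^2$ converges weakly to the uniform law on $[-1,1]$.
\end{enumerate}
\end{theorem}

In the second case, the decay rates are spread uniformly over the interval
\[
\Big[\bar a-\frac{\sigma^2}\Lambda,\ \bar a+\frac{\sigma^2}\Lambda\Big].
\]
Yet the time average of $a$ along almost every classical trajectory equals $\bar a$.

\begin{example}\label{ex}
Let $n=2^r$, let $T$ be a multiple of $r$, and label the strands by the words of $r$ bits. Let $O_t$ act as $\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ on the bit number $t$ mod $r$. Every vertex then has degree four. Choose any lengths in $[1,2]$ which are linearly independent over $\Q$. On $e=(t,j)$, take $a=a_0\pm\varepsilon/\ell_e$, where $a_0\geq\varepsilon>0$ and the sign is given by the bit number $t-1$ mod $r$ of $j$.

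Each step of the walker resamples one bit, so its position after $r$ steps is uniform. Since $(1-1/n)^n\leq\frac12$, we have $\tau\leq rn$. Moreover $\bar a=a_0$, and the variables $b_{t,X_t}=\pm\varepsilon$, $1\leq t\leq T$, are independent, so $\sigma^2=T\varepsilon^2$. Let $r\to+\infty$, with $T\geq(rn)^{p(p+3)}$ and $\varepsilon=T^{-1/2}$. Then Theorems \ref{t:local}(i) and \ref{t:rates}(ii) apply, with $\sigma=1$.
\end{example}

\subsection{Related literature on non-selfadjoint problems}

Besides \cite{RR}, the high frequency spectrum of damped graphs was studied by Freitas and Lipovsk\'y \cite{FL}. For commensurate lengths they obtained finitely many limiting decay rates. Ingremeau \cite{In} described the macroscopic distribution of the resonances of large weakly open graphs. Gutkin and Osipov \cite{GO} derived universal laws near the edge of the spectrum of non-unitary graphs, at a physical level of rigour. On a compact manifold with ergodic geodesic flow, Sj\"ostrand \cite{Sj} proved that the decay rates concentrate at $\bar a$, and Anantharaman \cite{An} bounded the number of exceptions in negative curvature. Theorem \ref{t:rates} gives the exact shape of the deviations from $\bar a$ on ring graphs.

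Concerning spectral correlations on graphs, we refer to the survey \cite{BGn}, and to \cite{MO} for mesoscopic statistics of random graphs. Akila and Gutkin \cite{AG} observed that undamped unidirectional graphs have a doubly degenerate spectrum with statistics of unitary type. The case $a=0$ of Theorem \ref{t:main} proves this for long rings. For evidence on the conjecture of \cite{GHS} in open quantum systems, see \cite{AKMP}. To our knowledge, Ginibre statistics had not been proved for a deterministic wave equation, on a graph or elsewhere.

Several ideas of the proof come from earlier work. Diffusion limits for transfer matrices of long, weakly disordered strips were obtained by Bachmann and De Roeck \cite{BD}. Valk\'o and Vir\'ag \cite{VV} used such a limit to derive Wigner--Dyson statistics for selfadjoint random operators on long boxes. Lemma \ref{l:haar} is a form of Oliveira's coupling \cite{Ol}. Its link with meeting times appears in the work of Sepehri \cite{Se}, and meeting times are also used for random optical networks in \cite{Sh}. Lemma \ref{l:KK} restates a result of Kieburg and K\"osters \cite{KK}. The additivity of the triangular factors of an isotropic product goes back to Newman \cite{Ne}. We include the short proofs of these facts in the form that we need. The new point is the comparison of the damped secular function, for deterministic lengths and damping, with an isotropic product. This comparison is polynomial in the width, which gives access to the local statistics.

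\subsection{The case of more general graphs}

We do not prove the conjecture of \cite{GHS} for general graphs. Three restrictions are essential in our argument. First, the vertices do not reflect. This excludes Kirchhoff conditions, and also the point dampers proposed in \cite{RR}. With reflections, time reversal symmetry should lead to the statistics of complex symmetric matrices. Secondly, the ring is long compared with its width, so we say nothing about graphs of small diameter such as expanders. Finally, the fluctuations of the damping on each edge are small. We have not tried to optimize the exponents.

\subsection{Organization of the paper}

In Section \ref{s:framework} we derive the secular equation and prove Proposition \ref{p:BG}. In Section \ref{s:monodromy} we use the classical walker to replace the monodromy matrix by a product with independent Haar factors. In Section \ref{s:zeros} we compare the zeros of the two secular functions, and we compute those of the second. The theorems are proved in Section \ref{s:proofs}.

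\subsection{Notation}

A function on $\nn$ is identified with a diagonal matrix. In products over $t$, larger indices stand on the left. The operator norm is $\nr\cdot$, the Hilbert--Schmidt norm is $\hs\cdot$, and $s_{\min}$ is the least singular value. A \emph{Haar matrix} is uniformly distributed on the unitary group $U(n)$.

From Section \ref{s:blocks} on, $C$ and the constants in $\Oc(\cdot)$ depend only on $K$, while $p$ is an absolute constant. Both $C$ and $p$ may increase from line to line.

\section{Spectral framework and first properties}\label{s:framework}

\subsection{The secular equation}\label{s:secular}

On each edge, a mode satisfies
\begin{equation}\label{e:ode}
w''+(k^2+2ika)w=0 .
\end{equation}
Let $\mathcal M(k)$ be the $2n\times2n$ matrix which carries $(w_1(0),w_1'(0))$ once around the ring, using \eqref{e:ode} and \eqref{e:vertex}. The eigenfrequencies are the zeros of the entire function $\mathcal D(k)=\det(1-\mathcal M(k))$. The imaginary part of the identity $\langle(H-2ika-k^2)w,w\rangle=0$ shows that
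\begin{equation}\label{e:strip}
-\nr a_\infty\leq\Im k\leq0\qquad\text{if }\Re k\neq0 .
\end{equation}

For $\theta=(\theta_{t,j})$ in the torus $(\R/2\pi\Z)^{nT}$ and $z\in\C$, we set
\[
M_\theta(z)=\prod_{t=1}^TO_t\,e^{i\theta_t}\,e^{iz\ell_t/\Lambda-b_t},\qquad f_\theta(z)=\det\big(1-M_\theta(z)\big).
\]
Here $\theta_t$, $\ell_t$ and $b_t$ are diagonal matrices. Since $\sum_eb_e=0$, we have $\abs{\det M_\theta(z)}=e^{-n\Im z}$.

\begin{lemma}\label{l:secular}
As $x\to+\infty$, locally uniformly in $z\in\C$, we have
\[
(-1)^n\det\big(M_{x\ell}(z)\big)\,\mathcal D\Big(x+\frac z\Lambda-i\bar a\Big)-f_{x\ell}(z)^2\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
\stepp On an edge $e$ with coordinate $\xi$, set $w_\pm=w\pm w'/(ik)$. Then \eqref{e:ode} becomes
\[
w_\pm'=\pm ikw_\pm\mp a(w_++w_-).
\]
Let $A(\xi)=\int_0^\xi a$. The pair $e^{\mp(ik\xi-A)}w_\pm$ solves a system $Y'=NY$, where $N$ has zero diagonal and has $\mp a\,e^{\mp2(ik\xi-A)}$ as its other entries.

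Let $\Re k\to+\infty$ with $\Im k$ bounded. Then $N$ stays bounded, and $\tilde N(\xi)=\int_0^\xi N$ tends to $0$ uniformly by the Riemann--Lebesgue lemma. The fundamental matrix is thus bounded, and it satisfies
\[
Y(\xi)-1=\tilde N(\xi)Y(\xi)-\int_0^\xi\tilde NNY\longrightarrow0 .
\]
So, up to $o(1)$, the edge multiplies $w_\pm$ by $e^{\pm(ik\ell_e-A(\ell_e))}$. For $k=x+z/\Lambda-i\bar a$ we have
\[
ik\ell_e-A(\ell_e)=ix\ell_e+iz\ell_e/\Lambda-b_e .
\]

\stepp By \eqref{e:vertex}, the vertices multiply both $w_+$ and $w_-$ by $O_t$. Write $M=M_{x\ell}(z)$. Since $O_t$ is real orthogonal, $\mathcal M(k)$ is given in the variables $(w_+,w_-)$ by $M\oplus(M^{\mathsf T})^{-1}+o(1)$. The matrices $M$ and $M^{-1}$ are bounded, and
\[
\det\big(1-(M^{\mathsf T})^{-1}\big)=(-1)^n\,\frac{\det(1-M)}{\det M}.
\]
The lemma follows.
\end{proof}

\subsection{Distribution of the eigenfrequencies by ergodic averaging}

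For $\f\in C_c(\C,\R)$, let $Z_\theta(\f)$ be the sum of $\f$ over the zeros of $f_\theta$, counted with multiplicities. From now on $\theta$ is uniformly distributed on the torus, and we \emph{define} $\Nc_\G=Z_\theta$. If $\f$ is $C^2$, we have
\begin{equation}\label{e:PL}
Z_\theta(\f)=\frac1{2\pi}\int_\C\Delta\f(z)\log\abs{f_\theta(z)}\,d^2z .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:BG}]
\stepp There is $y_0$ such that, for all $\theta$, we have $\nr{M_\theta(z)}<1$ if $\Im z\geq y_0$ and $\nr{M_\theta(z)^{-1}}<1$ if $\Im z\leq-y_0$. The zeros of $f_\theta$ therefore lie in a fixed strip, and no $f_\theta$ vanishes identically. By Hurwitz's theorem, $Z_\theta(\f)$ is continuous in $\theta$.

Suppose that $x_m\to+\infty$ and that $x_m\ell$ tends to $\theta$ in the torus. Lemma \ref{l:secular} and Hurwitz's theorem give $\Nc_{x_m}(\f)\to Z_\theta(\f)$. By compactness, $\Nc_x(\f)-Z_{x\ell}(\f)\to0$ as $x\to+\infty$. The flow $x\mapsto x\ell$ is equidistributed in the torus, and (i) follows.

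\stepp We have $f_\theta(z+x)=f_{\theta+x\ell/\Lambda}(z)$ for real $x$, so $J(y)=\E\log\abs{f_\theta(x+iy)}$ does not depend on $x$. Adding $\omega$ to all the phases of the first layer multiplies $M_\theta$ by $e^{i\omega}$. Averaging over $\omega$, we see that $J(y)$ is the expectation of $\sum_j\log^+\abs{\lambda_j}$, where the $\lambda_j$ are the eigenvalues of $M_\theta(iy)$. Hence $J(y)=0$ for $y\geq y_0$, and $J(y)=-ny$ for $y\leq-y_0$.

Let $\chi,\psi\in C_c^2(\R)$, with $\chi\geq0$ and $\int\chi=2\pi$, and write $(\chi\otimes\psi)(x+iy)=\chi(x)\psi(y)$. By \eqref{e:PL} we have $\E\,\Nc_\G(\chi\otimes\psi)=\int\psi''J$. So $\mu_\G:=J''/n$ is a compactly supported probability measure, and
\begin{equation}\label{e:mu}
\int\psi\,d\mu_\G=\frac1n\,\E\,\Nc_\G(\chi\otimes\psi).
\end{equation}

By the first step and \eqref{e:strip}, the number of eigenfrequencies whose real part lies in a unit interval of $(0,+\infty)$ is bounded. Therefore
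\[
\frac1R\int_0^R\Nc_x(\chi\otimes\psi)\,dx=\frac\pi{\Lambda R}\sum_{0<\Re k\leq R}\psi\big(\Lambda(\Im k+\bar a)\big)+o(1).
\]
By (i) and \eqref{e:mu}, the left-hand side tends to $n\int\psi\,d\mu_\G$. Taking first $\psi=1$ on a large interval, and then a general $\psi$, we get (ii).
\end{proof}

We now remove the mean of each layer. Set
\[
\beta_t(j)=-b_{t,j}+\frac1n\sum_lb_{t,l},\qquad d_t(j)=\frac1\Lambda\Big(\ell_{t,j}-\frac1n\sum_l\ell_{t,l}\Big).
\]
The layer means of $b$ add up to $0$, and those of $\ell/\Lambda$ add up to $1$. Hence
\begin{equation}\label{e:G}
M_\theta(z)=e^{iz}G(z),\qquad G(z)=\prod_{t=1}^TO_t\,e^{i\theta_t}\,e^{\beta_t+izd_t},\qquad \sigma^2=\E\Big(\sum_{t=1}^T\beta_t(X_t)\Big)^2 .
\end{equation}
The functions $\beta_t$ and $d_t$ have mean zero. Under $(\mathrm H_K)$ they satisfy $\abs{\beta_t}\leq2KT^{-1/2}$ and $\abs{d_t}\leq K/T$.

\section{The monodromy matrix and the classical walker}\label{s:monodromy}

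\subsection{One walker and two walkers}

By the Markov property, two independent walkers fail to meet during $g$ steps with probability at most $2^{-\lfloor g/\tau\rfloor}$.

\begin{lemma}\label{l:mix}
We have $n\leq3\tau$. Moreover, for all $t$, $g$, $i$ and $j$,
\[
\Big|\Pb(X_{t+g}=i\mid X_t=j)-\frac1n\Big|\leq2^{-\lfloor g/\tau\rfloor}.
\]
\end{lemma}

\begin{proof}
Two independent stationary walkers coincide at a given step with probability $1/n$. They start on different edges with probability $1-1/n$, so $\frac12(1-1/n)\leq\tau/n$. This gives $n\leq2\tau+1\leq 3\tau$. For the second statement, run a walker started at $j$ and a stationary walker independently until they meet, and let them move together afterwards.
\end{proof}

Let $I$ be an interval of layers in $\llbracket1,T\rrbracket$, and let $\gamma=(\gamma_t)$ be complex functions on $\nn$. We set
\[
G_I^\gamma=\prod_{t\in I}O_t\,e^{i\theta_t}e^{\gamma_t},\qquad S_I^\gamma=\sum_{t\in I}\gamma_t(X_t).
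\]
The next lemma says that second moments are exactly classical. It allows us to change the damping or the lengths without losing any cancellation.

\begin{lemma}\label{l:L2}
For all $\gamma$ and $\gamma'$, we have
\[
\E\hs{G_I^\gamma}^2=n\,\E\big|e^{S_I^\gamma}\big|^2,\qquad \E\hs{G_I^\gamma-G_I^{\gamma'}}^2=n\,\E\big|e^{S_I^\gamma}-e^{S_I^{\gamma'}}\big|^2 .
\]
\end{lemma}

\begin{proof}
An entry of $G_I^\gamma$ is a sum over the paths $(j_t)$ with given endpoints of the terms
\[
\prod_{t\in I}O_t(j_{t+1},j_t)\,e^{i\theta_{t,j_t}}\,e^{\gamma_t(j_t)} .
\]
Different paths give different characters of the torus, and these are orthonormal. The number $\prod_tO_t(j_{t+1},j_t)^2$ is $n$ times the probability of the path for the stationary walker. We conclude by summing over the endpoints.
\end{proof}

Two walkers control the whole law of an undamped product.

\begin{lemma}\label{l:haar}
Let $I$ be an interval of $g$ layers, and let $U=\prod_{t\in I}O_te^{i\theta_t}$. On an extension of the probability space, there is a Haar matrix $\tilde U$ such that
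\[
\E\hs{U-\tilde U}^2\leq\pi^2n\,2^{-\lfloor(g-1)/\tau\rfloor}.
\]
\end{lemma}

\begin{proof}
\stepp We number the layers from $1$ to $g$. Let $e^{iN_0}$ be a Haar matrix independent of $\theta$, where $N_0$ is Hermitian and $\hs{N_0}^2\leq\pi^2n$. For $r\in[0,1]$, set $W_0(r)=e^{irN_0}$ and $N_0(r)=N_0$. Then define, by induction on $t$,
\begin{gather*}
\theta_t(r)=\theta_t-\int_0^r\diag N_{t-1}(r')\,dr',\qquad W_t(r)=O_te^{i\theta_t(r)}W_{t-1}(r),\\
N_t(r)=O_te^{i\theta_t(r)}\big(N_{t-1}(r)-\diag N_{t-1}(r)\big)e^{-i\theta_t(r)}O_t^{\mathsf T},
\end{gather*}
where $\diag$ is the diagonal part of a matrix. By induction, $\partial_rW_t=iN_tW_t$.

Both $N_{t-1}(r)$ and $\theta_t(r)-\theta_t$ are functions of $(N_0,\theta_1,\dots,\theta_{t-1})$. Given these variables, $\theta_t(r)$ is thus uniform. In particular, $(\theta_1(1),\dots,\theta_g(1))$ is independent of $N_0$, and $\tilde U=W_g(1)$ is a Haar matrix. On the other hand, $W_g(0)=U$.

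\stepp Fix $r$. The functions $e^{i(\theta_{t,l}-\theta_{t,l'})}$ with $l\neq l'$ are orthonormal. So
\[
\E\abs{N_t(r)_{ij}}^2=\sum_{l\neq l'}O_t(i,l)^2\,O_t(j,l')^2\;\E\abs{N_{t-1}(r)_{ll'}}^2 .
\]
This is the evolution of two independent walkers which are killed when they meet. Hence $\E\hs{N_g(r)}^2\leq2^{-\lfloor(g-1)/\tau\rfloor}\pi^2n$. Since $\hs{\tilde U-U}\leq\int_0^1\hs{N_g(r)}\,dr$, the lemma follows.
\end{proof}

\subsection{Blocks and gaps}\label{s:blocks}

Until the end of Section \ref{s:zeros}, we work under the assumptions of Theorem \ref{t:main}. Thus $n\leq3\tau\leq3T^{1/100}$, and we may assume that $T$ is larger than any given constant depending on $K$. We set
\[
g=\lceil T^{1/50}\rceil,\qquad B=\lceil T^{1/8}\rceil,\qquad \delta=2^{-\lfloor(g-1)/\tau\rfloor},\qquad \eta=4KBT^{-1/2}.
\]
Then $\delta\leq T^{-20}$, $\eta=\Oc(T^{-3/8})$ and $n\eta\leq\frac1{10}$.

We cut $\llbracket1,T\rrbracket$ into consecutive intervals $J_0,I_1,J_1,\dots,I_m,J_m$. The \emph{gaps} $J_\nu$ have $g$ layers, and the \emph{blocks} $I_\nu$ have between $B$ and $2B$ layers. We have $m\leq T^{7/8}$ and $\sum_{t\in I_\nu}\nr{\beta_t}\leq\eta$.

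\begin{lemma}\label{l:exp}
Let $\gamma$ be $\beta$ or $d$, and let $\mathcal I$ be a set of blocks or a set of gaps. Set $S=\sum_{I\in\mathcal I}S_I^\gamma$ and $V=\sum_{I\in\mathcal I}\E(S_I^\gamma)^2$. Then, for $\lambda\in\R$,
\[
\E\,e^{\lambda S}\leq2\exp\big(\lambda^2e^{\abs\lambda}V\big),\qquad \abs{\E S^2-V}\leq T^{-10}.
\]
\end{lemma}

\begin{proof}
Each $S_I^\gamma$ has mean zero and is bounded by $1$. Hence
\begin{equation}\label{e:one}
\E\,e^{\lambda S_I^\gamma}\leq1+\lambda^2e^{\abs\lambda}\,\E(S_I^\gamma)^2 .
\end{equation}
Two intervals of $\mathcal I$ are separated by at least $g$ layers. Condition on the path up to the end of one of them. By Lemma \ref{l:mix}, the law of the path on any later one has a density in $[1-n\delta,1+n\delta]$ with respect to its stationary law. The first bound follows by successive conditioning, since $(1+n\delta)^{m+1}\leq2$. Moreover, each of the at most $(m+1)^2$ cross terms in $\E S^2$ is bounded by $n\delta$. This gives the second bound.
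\end{proof}

We write
\[
S_\nu=S_{I_\nu}^\beta,\qquad S=\sum_{\nu=1}^mS_\nu,\qquad \tilde\sigma^2=\sum_{\nu=1}^m\E S_\nu^2 .
\]
For $\beta$ on the gaps, the quantity $V$ of Lemma \ref{l:exp} is $\Oc(mg^2/T)=\Oc(T^{-1/12})$. For $d$, on the blocks or on the gaps, it is $\Oc(mB^2/T^2)=\Oc(T^{-7/8})$. By \eqref{e:G} and the triangle inequality in $L^2$, we get $\abs{\tilde\sigma-\sigma}\leq CT^{-1/24}$. Therefore
\begin{equation}\label{e:sigma}
\tilde\sigma^2\leq C,\qquad \abs{\tilde\sigma^2-\sigma^2}\leq CT^{-1/24}.
\end{equation}

We now set $G_\nu=G_{I_\nu}^\beta$ and $U_\nu=\prod_{t\in J_\nu}O_te^{i\theta_t}$. We apply Lemma \ref{l:haar} to each gap, with independent auxiliary variables. This gives Haar matrices $\tilde U_\nu$ with $\E\hs{U_\nu-\tilde U_\nu}^2\leq\pi^2n\delta$. The pairs $(U_\nu,\tilde U_\nu)$ and the matrices $G_\nu$ are all independent. Let
\[
G_*=\tilde U_mG_m\tilde U_{m-1}\cdots\tilde U_1G_1\tilde U_0 .
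\]

\begin{proposition}\label{p:compare}
For $\abs z\leq K$, we have
\[
\E\hs{G(z)}^2+\E\hs{G_*}^2\leq Cn,\qquad \E\hs{G(z)-G_*}\leq C\sqrt n\,T^{-1/48}.
\]
\end{proposition}

\begin{proof}
\stepp We first remove the terms $izd_t$, and the damping in the gaps. This produces
\[
G_0=U_mG_mU_{m-1}\cdots U_1G_1U_0 .
\]
Write $\sum_t(\beta_t+izd_t)(X_t)=S+S'$. The term $S'$ is a linear combination, with bounded coefficients, of the three sums estimated before \eqref{e:sigma}. Lemma \ref{l:exp} and H\"older's inequality give
\[
\E\abs{S'}^2\leq CT^{-1/12},\qquad \E\,e^{4\abs S+6\abs{S'}}\leq C .
\]
Moreover $\abs{e^{S+S'}-e^S}^2\leq\abs{S'}\,e^{2\abs S+3\abs{S'}}$. By Lemma \ref{l:L2} and the Cauchy--Schwarz inequality, we obtain $\E\hs{G(z)}^2\leq Cn$ and
\[
\E\hs{G(z)-G_0}^2\leq CnT^{-1/24}.
\]

\stepp Next we replace the gaps one at a time. We have
\[
G_0-G_*=\sum_{\nu=0}^mL_\nu\,(U_\nu-\tilde U_\nu)\,R_\nu,
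\]
where $L_\nu=U_mG_m\cdots U_{\nu+1}G_{\nu+1}$ and $R_\nu=G_\nu\tilde U_{\nu-1}\cdots G_1\tilde U_0$, with $L_m=R_0=1$. The three factors of each term are independent. By Lemmas \ref{l:L2} and \ref{l:exp}, $\E\hs{L_\nu}^2\leq Cn$.

For fixed matrices $A$, $A'$ and a Haar matrix $\tilde U$, we have $\E\hs{A\tilde UA'}^2=\hs A^2\hs{A'}^2/n$. With Lemma \ref{l:L2}, \eqref{e:one} and \eqref{e:sigma}, this gives
\[
\E\hs{R_\nu}^2=n\prod_{\nu'\leq\nu}\E\,e^{2S_{\nu'}}\leq Cn .
\]
The same bound holds for $G_*=\tilde U_mR_m$. Finally,
\[
\E\hs{G_0-G_*}\leq C(m+1)\,n\sqrt{n\delta}\leq CT^{-1},
\]
and the proof is complete.
\end{proof}

\section{Localization of the zeros}\label{s:zeros}

Let $f_*(z)=\det(1-e^{iz}G_*)$, and let $Z_*$ be the point process of its zeros. These are the $z$ for which $e^{-iz}$ is an eigenvalue of $G_*$.

\subsection{Comparison of the two secular functions}

The eigenvalues of a non-normal matrix may be very unstable, so Proposition \ref{p:compare} is not sufficient by itself. We use the following result of Rudelson and Vershynin \cite[Th.~1.1]{RV}. There are absolute constants $c_0,C_0>0$ such that, for $n\geq2$, for every fixed $n\times n$ matrix $A$ and for a Haar matrix $\tilde U$,
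\begin{equation}\label{e:RV}
\Pb\big(s_{\min}(A+\tilde U)\leq\varepsilon\big)\leq\varepsilon^{c_0}n^{C_0},\qquad\varepsilon>0 .
\end{equation}

\begin{proposition}\label{p:zeros}
For $\f\in C^2(\C,\R)$ supported in $\{\abs z\leq K\}$, we have
\[
\E\abs{Z_\theta(\f)-Z_*(\f)}\leq C\,\nr\f_{C^2}\,n^p\,T^{-1/p}.
\]
\end{proposition}

\begin{proof}
By \eqref{e:PL} and its analogue for $Z_*$, it is enough to bound $\E\big|\log\abs{f_\theta(z)}-\log\abs{f_*(z)}\big|$ by $Cn^pT^{-1/p}$ for each fixed $z$ with $\abs z\leq K$. We set $A=e^{iz}G(z)$ and $A_*=e^{iz}G_*$.

\stepp For $\lambda\in\C$, the Fourier series of $\omega\mapsto\log\abs{1-e^{i\omega}\lambda}$ shows that its norm in $L^2(d\omega/2\pi)$ is at most $1+\log^+\abs\lambda$. The laws of $A$ and of $A_*$ are invariant under multiplication by $e^{i\omega}$. Summing over the eigenvalues and using Proposition \ref{p:compare}, we get
\begin{equation}\label{e:logL2}
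\big(\E\log^2\abs{f_\theta(z)}\big)^{1/2}+\big(\E\log^2\abs{f_*(z)}\big)^{1/2}\leq Cn^{3/2}.
\end{equation}

\stepp Let $\varepsilon=T^{-1/144}$. Let $\Omega$ be the event on which $s_{\min}(1-A_*)>\varepsilon$ and $\nr{A-A_*}\leq\varepsilon^2$. We have $s_{\min}(1-A_*)=s_{\min}(\tilde U_m^{-1}-e^{iz}R_m)$, and $\tilde U_m^{-1}$ is a Haar matrix independent of $R_m$. By \eqref{e:RV}, Proposition \ref{p:compare} and Markov's inequality,
\[
\Pb(\Omega^c)\leq\varepsilon^{c_0}n^{C_0}+C\sqrt n\,\varepsilon .
\]
On $\Omega$ we can write $1-A=(1-A_*)(1+N)$ with $\nr N\leq\varepsilon\leq\frac12$. So the two logarithms differ there by at most $2n\varepsilon$. By \eqref{e:logL2}, the contribution of $\Omega^c$ is at most $Cn^{3/2}\,\Pb(\Omega^c)^{1/2}$. This proves the estimate.
\end{proof}

\subsection{Eigenvalues of isotropic matrices}

For $z_1,\dots,z_n\in\C$, we set
\[
\Vc(z)=\det\big(e^{-i\rho_lz_j/2}\big)_{j,l},\qquad\text{so that}\qquad\abs{\Vc(z)}=\prod_{j<l}\Big|2\sin\frac{z_j-z_l}2\Big| .
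\]
Given $\alpha\in\R^n$, choose $x\in(\R/2\pi\Z)^n$ with density proportional to $\abs{\Vc(x+i\alpha)}^2$. We denote by $\Pi_\alpha$ the point process formed by the points $x_j+i\alpha_j$ and their translates by $2\pi\Z$. Its law is a symmetric function of $\alpha$. When $\alpha$ is random, this choice is made conditionally on $\alpha$. The $n!$ terms of the determinant are orthogonal functions of $x$, so
\begin{equation}\label{e:perm}
\int\abs{\Vc(x+i\alpha)}^2\frac{dx}{(2\pi)^n}=\sum_{\pi\in\mathfrak S_n}\exp\Big(\sum_{j}\rho_{\pi(j)}\alpha_j\Big).
\end{equation}

For $v\geq0$, let $\alpha^v$ be the Gaussian vector in $\R^n$ with mean $v\rho$ and covariance $v(\delta_{jl}-1/n)_{j,l}$.

\begin{lemma}\label{l:gas}
\begin{enumerate}[\rm(i)]
\item The process $\Pi_{\alpha^v}$ has the law of $\Cc_{n,v}$.
\item For $\f$ and $F$ as in Theorem \ref{t:main}, the function $\Psi(\alpha)=\E\,F(\Pi_\alpha(\f))$ is Lipschitz on $\R^n$, with constant at most $Cn^3\nr\f_{C^1}$.
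\end{enumerate}
\end{lemma}

\begin{proof}
\stepp The case $v=0$ of (i) is clear. For $v>0$, the vector $\alpha^v$ has a density proportional to $\exp(-\abs\alpha^2/2v+\rho\cdot\alpha)$ on the hyperplane $\sum_j\alpha_j=0$. Its symmetrization is proportional to $\exp(-\abs\alpha^2/2v)$ times the right-hand side of \eqref{e:perm}. Multiplying by the conditional density of $x$, we get \eqref{e:gas}.

\stepp For (ii), we may assume that $F(0)=0$. Then $\abs{F(\Pi_\alpha(\f))}\leq Cn\nr\f_\infty$. For fixed $x$, this quantity is $C\nr\f_{C^1}$-Lipschitz in each $\alpha_j$. The derivative $\partial_{\alpha_j}$ multiplies each term of $\Vc(x+i\alpha)$ by a number of modulus at most $n/2$. By orthogonality and the Cauchy--Schwarz inequality,
\[
\int\big|\partial_{\alpha_j}\abs\Vc^2\big|\,dx\leq n\int\abs\Vc^2\,dx .
\]
So the derivative in $\alpha_j$ of the normalized density of $x$ has $L^1$ norm at most $2n$. Hence $\Psi$ is $Cn^2\nr\f_{C^1}$-Lipschitz in each variable.
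\end{proof}

An invertible matrix $A$ is uniquely the product of a unitary matrix and an upper triangular matrix with positive diagonal. We write this diagonal as $(e^{\alpha_1(A)},\dots,e^{\alpha_n(A)})$. A random matrix is \emph{isotropic} if its law is invariant under left and right multiplication by unitary matrices. This is the case of $G_*$.

\begin{lemma}\label{l:KK}
If $A$ is isotropic and invertible, then the zeros of $\det(1-e^{iz}A)$ have the law of $\Pi_{\alpha(A)}$.
\end{lemma}

\begin{proof}
\stepp Assume first that $A$ has a density $P$. For $r\in(0,+\infty)^n$, set $Q(r)=\int P(r+N)\,dN$, where $r$ is seen as a diagonal matrix and $N$ runs over the strictly upper triangular matrices. We use the classical Jacobians of the Schur and QR decompositions (see \cite[\S2.1]{KK}), together with the invariance of $P$.

The first shows that the eigenvalues of $A$, listed in random order, have a density proportional to
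\[
\prod_{j<l}\abs{\lambda_j-\lambda_l}^2\;Q(\abs{\lambda_1},\dots,\abs{\lambda_n}).
\]
In particular, $Q$ is symmetric. Write $\lambda_j=e^{-iz_j}$. Given the moduli $r_j=e^{\Im z_j}$, the real parts of the $z_j$ have a density proportional to $\abs{\Vc(z)}^2$. Integrating over the arguments, we find that the moduli have a density proportional to
\[
Q(r)\sum_{\pi\in\mathfrak S_n}\prod_jr_{\pi(j)}^{2(n-j)+1}.
\]
The second Jacobian shows that $(e^{\alpha_j(A)})_j$ has a density proportional to $Q(r)\prod_jr_j^{2(n-j)+1}$. So the moduli and the $e^{\alpha_j(A)}$ have the same law up to ordering, as required.

\stepp In general, we multiply $A$ by an independent isotropic matrix which has a density and whose singular values lie in $[1,1+\varepsilon]$. The product is isotropic, it has a density, and it converges in law to $A$ as $\varepsilon\to0$. Both laws in the statement pass to the limit.
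\end{proof}

\subsection{A central limit theorem for the triangular factor}

It remains to find the law of $\alpha(G_*)$. This is where the classical variance appears.

\begin{proposition}\label{p:clt}
Let $v=n\sigma^2/(n^2-1)$. For every $1$-Lipschitz function $\Psi:\R^n\to\R$,
\[
\abs{\E\,\Psi(\alpha(G_*))-\E\,\Psi(\alpha^v)}\leq Cn^pT^{-1/p}.
\]
\end{proposition}

\begin{proof}
\stepp Recall that $R_{\nu+1}=G_{\nu+1}\tilde U_\nu R_\nu$ and $\alpha(G_*)=\alpha(R_m)$. Let $W_\nu$ be the unitary factor of $R_\nu$. The diagonal of a product of upper triangular matrices is the product of their diagonals, so
\[
\alpha(R_{\nu+1})=\alpha(G_{\nu+1}\tilde U_\nu W_\nu)+\alpha(R_\nu).
\]
The matrix $\tilde U_\nu W_\nu$ is a Haar matrix, independent of $G_{\nu+1}$ and of $R_1,\dots,R_\nu$. Hence $\alpha(G_*)$ is a sum of independent vectors $\xi^1,\dots,\xi^m$, where $\xi^\nu$ has the law of $\alpha(G_\nu\tilde U)$ for an independent Haar matrix $\tilde U$.

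\stepp Fix $\nu$, and write $\xi=\alpha(G_\nu\tilde U)$ and $(G_\nu\tilde U)^*(G_\nu\tilde U)=e^{2Y}$ with $Y$ Hermitian. Since each $\beta_t$ has mean zero, $\abs{\det G_\nu}=1$ and $\tr Y=0$. Since $\nr{G_\nu^{\pm1}}\leq e^\eta$, we have $\nr Y\leq\eta$ and $\abs{\xi_j}\leq\eta$.

The number $e^{2(\xi_1+\dots+\xi_j)}$ is the leading principal minor of order $j$ of $e^{2Y}$. Expanding its logarithm to the second order, we get
\[
\xi_1+\dots+\xi_j=\sum_{i\leq j}Y_{ii}+\sum_{i\leq j<l}\abs{Y_{il}}^2+\Oc(n\eta^3).
\]
Consequently,
\begin{equation}\label{e:xi}
\xi_j=Y_{jj}+\sum_{l>j}\abs{Y_{jl}}^2-\sum_{i<j}\abs{Y_{ij}}^2+\Oc(n\eta^3)=Y_{jj}+\Oc(\eta^2).
\end{equation}

The law of $Y$ is invariant under unitary conjugation, and $U(n)$ acts irreducibly on the traceless Hermitian matrices. So $\E Y=0$ and, with $c=\E\tr Y^2/(n^2-1)$,
\[
\E\,Y_{jj}Y_{ll}=c\Big(\delta_{jl}-\frac1n\Big),\qquad \E\abs{Y_{jl}}^2=c\quad\text{for }j\neq l .
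\]
To find $c$ we use Lemma \ref{l:L2}, which gives $\E\tr e^{2Y}=n\,\E\,e^{2S_\nu}$. Recall that $\E S_\nu=0$ and $\abs{S_\nu}\leq\eta$. Expanding both sides to the second order, we obtain
\[
c=v_\nu+\Oc(\eta^3),\qquad\text{where}\quad v_\nu=\frac{n\,\E S_\nu^2}{n^2-1}\leq\eta^2 .
\]
By \eqref{e:xi}, we conclude that
\[
\E\,\xi_j=v_\nu\rho_j+\Oc(n\eta^3),\qquad \E\,\xi_j\xi_l=v_\nu\Big(\delta_{jl}-\frac1n\Big)+\Oc(\eta^3).
\]
Since $v_\nu\rho_j=\Oc(\eta^2)$, the first and second moments of $\xi^\nu$ agree with those of $\alpha^{v_\nu}$ up to $\Oc(n\eta^3)$, entry by entry. The third absolute moments of both vectors are $\Oc(n^{3/2}\eta^3)$.

\stepp We conclude by Lindeberg's method. Let $\Psi_h$ be the convolution of $\Psi$ with the Gaussian density of covariance $h^2\,\mathrm{Id}$, where $h=T^{-1/12}$. Then $\abs{\Psi-\Psi_h}\leq h\sqrt n$, and the derivatives of $\Psi_h$ of orders one to three are $\Oc(h^{-2})$.

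We replace the vectors $\xi^\nu$ one at a time by independent copies of $\alpha^{v_\nu}$. By Taylor's formula, each replacement changes the expectation of $\Psi_h$ by $\Oc(n^p\eta^3h^{-2})$. The sum of the Gaussian vectors has the law of $\alpha^{\tilde v}$, with $\tilde v=n\tilde\sigma^2/(n^2-1)$. Since $m\eta^3=\Oc(T^{-1/4})$, we get
\[
\abs{\E\,\Psi(\alpha(G_*))-\E\,\Psi(\alpha^{\tilde v})}\leq Cn^pT^{-1/12}.
\]
Finally, we can realize $\alpha^v$ and $\alpha^{\tilde v}$ as $v\rho+\sqrt v\,N$ and $\tilde v\rho+\sqrt{\tilde v}\,N$, with the same centred Gaussian vector $N$. Then
\[
\E\abs{\alpha^v-\alpha^{\tilde v}}\leq n^{3/2}\abs{v-\tilde v}+\sqrt n\,\abs{v-\tilde v}^{1/2},
\]
and \eqref{e:sigma} finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{The limit process}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $\Nc_\G=Z_\theta$ and $F$ is $1$-Lipschitz, Proposition \ref{p:zeros} gives
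\[
\abs{\E\,F(\Nc_\G(\f))-\E\,F(Z_*(\f))}\leq C\nr\f_{C^2}\,n^pT^{-1/p}.
\]
Let $\Psi$ be as in Lemma \ref{l:gas}. By Lemma \ref{l:KK} we have $\E\,F(Z_*(\f))=\E\,\Psi(\alpha(G_*))$. By Lemma \ref{l:gas}(i) we have $\E\,F(\Cc_{n,v}(\f))=\E\,\Psi(\alpha^v)$. These two numbers differ by at most $C\nr\f_{C^2}\,n^pT^{-1/p}$, by Lemma \ref{l:gas}(ii) and Proposition \ref{p:clt}. We conclude with $n\leq3\tau$.
\end{proof}

We now fix $p\geq10$ as in Theorem \ref{t:main}. Along an admissible sequence, the condition $T\geq C\tau^{100}$ eventually holds, and
\begin{equation}\label{e:adm}
n^2\tau^pT^{-1/p}\leq9\,\tau^{p+2}\,T^{-1/p}\leq9\,T^{-\frac1{p(p+3)}}\longrightarrow0 .
\end{equation}
The assumption $(\mathrm H_K)$ is preserved when $K$ increases. So Theorem \ref{t:main} allows us to replace $\Nc_\G$ by $\Cc_{n,v}$ for any test functions with uniformly bounded supports and with $C^2$ norms $\Oc(n^2)$.

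\subsection{Local statistics}

\begin{proof}[Proof of Theorem \ref{t:local}]
\stepp In both cases $v\to0$ and $1/v=\Oc(n^2)$. After rescaling, a fixed test function in $C_c^2(\C)$ thus has a bounded support and a $C^2$ norm $\Oc(n^2)$. The laws of such linear statistics determine the convergence of point processes. By \eqref{e:adm}, it is enough to prove the theorem for $\Cc_{n,v}$.

We translate $\Cc_{n,v}$ by $iy^*$, where $y^*$ is an independent centred Gaussian variable of variance $v/n$. This does not affect the limits, since $y^*/\sqrt v\to0$ in probability in the first case, and $ny^*\to0$ in the second. The vector $\alpha^v+y^*(1,\dots,1)$ has mean $v\rho$ and covariance $v\,\mathrm{Id}$. As in Lemma \ref{l:gas}, the translated points therefore have a density proportional to
\[
\abs{\Vc(z)}^2\exp\Big(-\frac1{2v}\sum_j(\Im z_j)^2\Big)
\]
on $\{-\pi\leq\Re z<\pi\}^n$, now without any constraint. This is a multiple of $\abs{\det(\psi_{\rho_l/2}(z_j))}^2$, where
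\[
\psi_\kappa(x+iy)=(2\pi)^{-3/4}\,v^{-1/4}\exp\Big(-i\kappa x-\frac{(y-2v\kappa)^2}{4v}\Big).
\]
The functions $\psi_\kappa$ with $\kappa\in\{-\frac{n-1}2,\dots,\frac{n-1}2\}$ are orthonormal on the strip $\{-\pi\leq\Re z<\pi\}$. So the process is determinantal on this strip, with kernel
\[
\mathsf K(z,z')=\sum_\kappa\psi_\kappa(z)\overline{\psi_\kappa(z')} .
\]
It suffices to prove that the rescaled kernels converge locally uniformly. We may multiply them by factors $e^{i(\omega(\zeta)-\omega(\zeta'))}$ with $\omega$ real, since these do not change the process.

\stepp In case (i), set $z=is\sigma^2+2\sqrt v\,\zeta$, and similarly for $z'$. Let $\kappa_0=s\sigma^2/(2v)$ and $r=\sqrt v\,(\kappa-\kappa_0)$. The variable $r$ runs over a progression of step $\sqrt v\to0$. Its endpoints are equivalent to $(\pm1-s)\,n\sqrt v/2$, and they tend to $\pm\infty$ because $n^2v\sim n\sigma^2\to+\infty$.

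Write $\zeta=\zeta_1+i\zeta_2$. Up to the factor $e^{-i\kappa_0\Re(z-z')}$, the rescaled kernel $4v\,\mathsf K(z,z')$ is a Riemann sum, which converges locally uniformly to
\[
\frac4{(2\pi)^{3/2}}\int_\R e^{-2ir(\zeta_1-\zeta_1')-(\zeta_2-r)^2-(\zeta_2'-r)^2}\,dr=\frac1\pi\,e^{-\frac12\abs{\zeta-\zeta'}^2-i(\zeta_1-\zeta_1')(\zeta_2+\zeta_2')} .
\]
This is the Ginibre kernel multiplied by $e^{-i\zeta_1\zeta_2+i\zeta_1'\zeta_2'}$.

\stepp In case (ii), we have $n^2v\to u$. With $r=\kappa/n$, the rescaled kernel $n^{-2}\,\mathsf K(\zeta/n,\zeta'/n)$ is a Riemann sum for the integral in the statement. It converges to this integral locally uniformly.
\end{proof}

\subsection{The limit measure}

\begin{proof}[Proof of Theorem \ref{t:rates}]
Fix $\chi$ as in \eqref{e:mu}. In the definition of $\Pi_\alpha$, the law of $x$ is invariant under a common translation of the $x_j$. So each $x_j$ is uniform and, for $\psi\in C_c^2(\R)$,
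\[
\E\,\Cc_{n,v}(\chi\otimes\psi)=\sum_{j=1}^n\E\,\psi(\alpha_j^v).
\]
We apply Theorem \ref{t:main} with $F(x)=x$, and we use \eqref{e:mu} and \eqref{e:adm}. This gives
\begin{equation}\label{e:final}
\int\psi\,d\mu_\G-\frac1n\sum_{j=1}^n\E\,\psi(\alpha_j^v)\longrightarrow0,
\end{equation}
provided that $\psi$ has a bounded support and a $C^2$ norm $\Oc(n^2)$ along the sequence. The variable $\alpha_j^v$ is Gaussian, with mean $v\rho_j$ and variance $v(1-1/n)$. This proves the vague convergence in (i).

For (ii), we apply \eqref{e:final} to $\psi(\cdot/\sigma^2)$ with $\psi$ fixed. This is allowed since $\sigma^2\leq K$ and $\sigma^{-4}=\Oc(n^2)$. The variable $\alpha_j^v/\sigma^2$ has mean $n\rho_j/(n^2-1)$, and these means become equidistributed in $[-1,1]$. Its variance is at most $v/\sigma^4\sim1/(n\sigma^2)$, which tends to $0$. This proves the vague convergence in (ii).

In both cases the limit is a probability measure, so the convergence is weak.
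\end{proof}

\begin{thebibliography}{99}

\bibitem{AKMP} G.~Akemann, M.~Kieburg, A.~Mielke, T.~Prosen, \emph{Universal signature from integrability to chaos in dissipative open quantum systems}, Phys. Rev. Lett. 123 (2019), 254101.

\bibitem{AG} M.~Akila, B.~Gutkin, \emph{Spectral statistics of nearly unidirectional quantum graphs}, J. Phys. A 48 (2015), 345101.

\bibitem{An} N.~Anantharaman, \emph{Spectral deviations for the damped wave equation}, Geom. Funct. Anal. 20 (2010), 593--626.

\bibitem{BD} S.~Bachmann, W.~De Roeck, \emph{From the Anderson model on a strip to the DMPK equation and random matrix theory}, J. Stat. Phys. 139 (2010), 541--564.

\bibitem{BG} F.~Barra, P.~Gaspard, \emph{On the level spacing distribution in quantum graphs}, J. Stat. Phys. 101 (2000), 283--319.

\bibitem{BGn} G.~Berkolaiko, S.~Gnutzmann, \emph{Quantum graph models of quantum chaos: an introduction and some recent applications}, arXiv:2604.12690.

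\bibitem{BGS} O.~Bohigas, M.-J.~Giannoni, C.~Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. 52 (1984), 1--4.

\bibitem{CFS} Ph.~Choquard, P.~J.~Forrester, E.~R.~Smith, \emph{The two-dimensional one-component plasma at $\Gamma=2$: the semiperiodic strip}, J. Stat. Phys. 33 (1983), 13--22.

\bibitem{FL} P.~Freitas, J.~Lipovsk\'y, \emph{Eigenvalue asymptotics for the damped wave equation on metric graphs}, J. Differential Equations 263 (2017), 2780--2811.

\bibitem{FKS} Y.~V.~Fyodorov, B.~A.~Khoruzhenko, H.-J.~Sommers, \emph{Almost Hermitian random matrices: crossover from Wigner--Dyson to Ginibre eigenvalue statistics}, Phys. Rev. Lett. 79 (1997), 557--560.

\bibitem{GHS} R.~Grobe, F.~Haake, H.-J.~Sommers, \emph{Quantum distinction of regular and chaotic dissipative motion}, Phys. Rev. Lett. 61 (1988), 1899--1902.

\bibitem{GO} B.~Gutkin, V.~Al.~Osipov, \emph{Universality in spectral statistics of ``open'' quantum graphs}, arXiv:1308.2356.

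\bibitem{In} M.~Ingremeau, \emph{Scattering resonances of large weakly open quantum graphs}, arXiv:2012.08369.

\bibitem{KK} M.~Kieburg, H.~K\"osters, \emph{Exact relation between singular value and eigenvalue statistics}, Random Matrices Theory Appl. 5 (2016), 1650015.

\bibitem{KS} T.~Kottos, U.~Smilansky, \emph{Quantum chaos on graphs}, Phys. Rev. Lett. 79 (1997), 4794--4797.

\bibitem{MO} A.~Maltsev, M.~Osman, \emph{Mesoscopic linear statistics for two ensembles of random generalised quantum graphs}, arXiv:2607.02356.

\bibitem{Ne} C.~M.~Newman, \emph{The distribution of Lyapunov exponents: exact results for random matrices}, Comm. Math. Phys. 103 (1986), 121--126.

\bibitem{Ol} R.~I.~Oliveira, \emph{On the convergence to equilibrium of Kac's random walk on matrices}, Ann. Appl. Probab. 19 (2009), 1200--1231.

\bibitem{RR} G.~Rivi\`ere, J.~Royer, \emph{Spectrum of a non-selfadjoint quantum star graph}, arXiv:1911.04760.

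\bibitem{RV} M.~Rudelson, R.~Vershynin, \emph{Invertibility of random matrices: unitary and orthogonal perturbations}, J. Amer. Math. Soc. 27 (2014), 293--338.

\bibitem{Se} A.~Sepehri, \emph{From Ehrenfest to Heisenberg scales: a hierarchy of mixing times for a phase-randomized quantum baker walk}, arXiv:2609.32067.

\bibitem{Sh} L.~Shou, J.~T.~Iosue, Y.-X.~Wang, V.~Galitski, A.~V.~Gorshkov, \emph{Depth dependence of entanglement and circuit complexity in random linear optical networks}, arXiv:2604.14277.

\bibitem{Sj} J.~Sj\"ostrand, \emph{Asymptotic distribution of eigenfrequencies for damped wave equations}, Publ. Res. Inst. Math. Sci. 36 (2000), 573--611.

\bibitem{VV} B.~Valk\'o, B.~Vir\'ag, \emph{Random Schr\"odinger operators on long boxes, noise explosion and the GOE}, Trans. Amer. Math. Soc. 366 (2014), 3709--3728.

\end{thebibliography}

\end{document}
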